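\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{\mathsf{dist}}
\DeclareMathOperator{\diam}{\mathsf{diam}}
\DeclareMathOperator{\inr}{\mathsf{inr}}
\DeclareMathOperator{\Int}{\mathsf{Int}}

\title{\bf Expansive actions of abelian groups on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated abelian group acting by homeomorphisms
on a compact surface $M$. The action is expansive if there is
$\delta>0$ such that any two distinct points are moved more than
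$\delta$ apart by some element of $G$. We extend to all such groups a
theorem proved for cyclic groups by Hiraide and Lewowicz.

{\em Theorem:} If $M$ is the sphere, the projective plane or the Klein
bottle, the action is not expansive.
\end{abstract}

\tableofcontents

\section{Introduction}

{\em Notation:} $S$ is the round $2$-sphere. For $X,Y\subset S$ we
write $\Int X$ for the interior, $\diam X$ for the diameter, and
$\dist(X,Y)$ for the infimum of the distances between their points.
The {\em inradius} $\inr X$ is the supremum of the radii of the open
balls in $X$. A {\em disc} is a closed topological disc, and a {\em
continuum} is a nonempty compact connected set. Compact sets converge
in the Hausdorff metric.

$G$ is the group $\ZZ^d$, written multiplicatively. At most $(2n+1)^d$
of its elements have word length $|g|\le n$. Actions are by
homeomorphisms and need not be faithful. The sets $gX$, $g\in G$, are
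the {\em translates} of $X$. An action is {\em expansive} if there is
$\delta>0$ such that for all $x\ne y$ some $g$ satisfies
$\dist(gx,gy)>\delta$. On compact manifolds this property passes to
subgroups of finite index and to lifts to finite covers.

\smallskip
Jakobsen and Utz \cite{JU} showed in 1960 that the circle and the disc
have no expansive homeomorphisms. Ten years later O'Brien and Reddy
\cite{OR} constructed one on every closed orientable surface of
positive genus. The case of the sphere was settled by Hiraide
\cite{Hir} and Lewowicz \cite{Lew}:

\begin{theorem*}[\sc Hiraide, Lewowicz]
The sphere, the projective plane and the Klein bottle have no
expansive homeomorphisms.
\end{theorem*}

For larger groups the problem goes back to T.~Ward, who asked whether
a nilpotent group can act expansively on the circle (see
\cite[\S1]{SWXX} for the history). Shi and Zhou \cite{SZ} ruled out
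expansive $\ZZ^d$-actions on graphs, and Mai and Shi \cite{MS} treated
Peano continua with a free dendrite. Liang, Shi, Xie and Xu
\cite{LSXX} then dealt with all {\em Suslinian} continua, those in
which every family of disjoint nondegenerate subcontinua is countable:

\begin{theorem*}[\sc Liang--Shi--Xie--Xu]
A finitely generated group of subexponential growth cannot act
expansively on a nondegenerate Suslinian continuum.
\end{theorem*}

These results all depend on one-dimensional structure. To our
knowledge it has been open whether even $\ZZ^2$ can act expansively on
the sphere. We answer this in every rank, with no hypothesis of
smoothness or recurrence.

\begin{theorem}\label{th:main}
No action of $\ZZ^d$ on the $2$-sphere is expansive.
\end{theorem}

Because the rank is arbitrary, deck transformations can be added to
the group. This gives information about the torus.

\begin{corollary}\label{th:torus}
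In every expansive action of $\ZZ^d$ on the torus $\mathbb T^2$, some
element acts on $H_1(\mathbb T^2)$ by a hyperbolic matrix.
\end{corollary}

\begin{proof}
Otherwise the twelfth powers act by commuting unipotent matrices.
Passing to this subgroup, we may assume that $G$ fixes a primitive
class in $H^1(\mathbb T^2;\ZZ)$. Let $A$ be the corresponding infinite
cyclic cover, an open annulus with deck generator $\tau$. The lifts of
the elements of $G$ form a group $\tilde G$ in which $\tau$ is
central. Choose a $G$-invariant probability measure $\mu$ on $\mathbb
T^2$ and a continuous $\phi\colon A\to\RR$ with $\phi\tau=\phi+1$.
Then $\tilde g\mapsto\int(\phi\tilde g-\phi)\,d\mu$ is a homomorphism
taking $\tau$ to $1$. Commutators in $\tilde G$ are powers of $\tau$,
so they are trivial.

Thus $\tilde G$ is a finitely generated abelian group acting on the
sphere obtained by adding two ends to $A$. Any two distinct points of
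$A$ can be moved a definite distance apart in the lifted metric, and a
power of $\tau$ then brings one of them into a fixed compact subset of
$A$. Powers of $\tau$ also move any point of $A$ away from the ends.
So the action is expansive, contrary to Theorem \ref{th:main}.
\end{proof}

\begin{corollary}\label{th:all}
The torus is the only compact connected surface of nonnegative Euler
characteristic on which a finitely generated abelian group can act
expansively.
\end{corollary}

\begin{proof}
Boundary circles are excluded by \cite{SZ}. An action on the
projective plane or the Klein bottle lifts to an
orientation-preserving action on the sphere or the torus. In the
second case the lifts commute with the deck involution, so they
preserve its two rational eigenlines in homology and are not
hyperbolic.
\end{proof}

\subsection*{Discussion}

\begin{itemize}
\item Theorem \ref{th:main} does not extend to metabelian groups. The
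maps $z+1$, $z+i$ and $2z$ generate an expansive action on the Riemann
sphere.

\item It is not a formal consequence of the cyclic case. An expansive
$\ZZ^2$-action need not contain an expansive homeomorphism. Mouron
found, for each $d$, a continuum with an expansive $\ZZ^{d+1}$-action
and no expansive $\ZZ^d$-action (see \cite[\S1]{SWXX}). Ma\~n\'e's
theorem that expansiveness forces finite dimension also fails for
$\ZZ^2$ \cite{MT}.

\item It is not enough to assume that all nondegenerate continua are
expanded. A hyperbolic automorphism of $\mathbb T^2$ induces a
homeomorphism of the sphere $\mathbb T^2/\pm1$ with that property.
\end{itemize}

In Section \ref{sec:thin} we use the polynomial growth of $G$ to find
finitely many topological horseshoes, one of which is crossed by a
translate of any given nondegenerate continuum. Section
\ref{sec:leaves} extracts from them substitutes for stable and
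unstable arcs, and Section \ref{sec:markers} a finite list of continua
called markers. In Section \ref{sec:proof} we show that every marker
contains the boundaries of three discs with disjoint interiors, each
enclosing a translate of a marker. This forces exponential growth.

Several ideas are borrowed. The repeated doubling of subcontinua is
Kato's \cite{Kato}, and it is played against the growth of the group
in \cite{LSXX}. The forcing relation of Section \ref{sec:rect} is the
stretching relation of Kennedy and Yorke \cite{KY} and of Papini and
Zanolin \cite{PZ}. That a folded unstable arc obstructs expansiveness
is central to \cite{Hir,Lew} and to Mouron's work on tree-like
continua \cite{Mou}. We do not use the Hiraide--Lewowicz theorem
itself.

\paragraph{Open questions.} Can a finitely generated nilpotent group,
or a group of subexponential growth, act expansively on the sphere?
Does every expansive $\ZZ^d$-action on a closed surface contain an
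expansive homeomorphism?

\section{Rectangles}\label{sec:rect}

A {\em rectangle} is a disc $R\subset S$ parametrized by $[0,1]^2$.
Two parametrizations are identified if they give the same four sides:
the left and right {\em ends}, the {\em top} and the {\em bottom}. The
image of $[a,b]\times[0,1]$, $a<b$, under any of them is a {\em
column} of $R$, and the image of $[0,1]\times[a,b]$ is a {\em row}.
Columns and rows are again rectangles.

A compact set $X$ {\em crosses} $R$ if $X\cap R$ contains a continuum
meeting both ends. It {\em cuts} $R$ if $X\cap R$ contains a continuum
meeting the top and the bottom. Let $X',X''$ be disjoint continua in
$R$ that cross $R$, for example rows. A point of $R\setminus(X'\cup
X'')$ is {\em between} them if its component in that set misses the
top and the bottom. Every definition and statement in this section has
a transpose, in which rows are exchanged with columns and crossing
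with cutting.

We use the Schoenflies theorem freely, and also {\em boundary
bumping}: if a continuum $X$ is not contained in a closed set $C$,
every component of $X\cap C$ meets the frontier of $C$. The following
facts are standard plane topology; for background see \cite{Kur,Nad}.

\begin{description}
\item[(R1)] A compact set that crosses $R$ meets every compact set
that cuts $R$. A compact set that does not cross $R$ misses some arc
that cuts $R$, and so has a compact neighborhood that does not cross
$R$.

\item[(R2)] Finitely many disjoint continua in $R$ that cross $R$ have
disjoint neighborhoods in $R$ that are rows. Likewise, two or more
disjoint continua in a closed annulus, each joining its boundary
circles, have disjoint neighborhoods in the annulus that are
rectangles meeting these circles in their ends.

\item[(R3)] A continuum in $R$ that meets both ends of a column
crosses that column.
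\end{description}

\begin{lemma}\label{th:trap}
Let $P',P''$ be disjoint columns of $R$, and $C$ the smallest column
containing both. Let $X',X''$ be disjoint continua in $R$ that cross
$R$. Suppose a continuum $Y\subset S$ misses $X'\cup X''$, and has a
point that is between $P'$ and $P''$ and between $X'$ and $X''$. Then
either $Y$ crosses one of $P',P''$, or $Y$ lies in $\Int C$ and
between $X'$ and $X''$.
\end{lemma}

\begin{proof}
The component of $Y\cap C$ containing the point lies between $X'$ and
$X''$, so it misses the top and the bottom. If it meets an end of $C$,
it crosses $P'$ or $P''$. If not, it is all of $Y$ by boundary
bumping.
\end{proof}

\begin{definition}
A rectangle $Q$ {\em forces} a rectangle $R$, written $Q\to R$, if
every continuum that crosses $Q$ crosses $R$.
\end{definition}

By (R1) this holds if and only if every continuum that cuts $R$ cuts
$Q$, and in either form it suffices to test arcs. The relation is
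transitive and is preserved by homeomorphisms. A rectangle forces its
columns and is forced by its rows. Note the meaning of $gQ\to R$:
whenever $X$ crosses $Q$, the set $gX$ crosses $R$.

\begin{lemma}\label{th:split}
If every arc that crosses $Q$ has three disjoint subarcs that cross
$R$, then $Q$ has two disjoint columns that force $R$.
\end{lemma}

\begin{proof}
Call an arc in $Q$ {\em light} if it does not cross $R$. Small arcs
are light. Let $L_0$ be the closure of the union of the light arcs
starting on the left end of $Q$, and define $L_1$ similarly with the
right end. These are continua containing the respective ends.

If $L_0$ met $L_1$, some arc crossing $Q$ would consist of at most
three light arcs. Each of three disjoint subarcs crossing $R$ would
have to contain one of the two junctions, which is impossible. So by
(R2) the $L_0,L_1$ have disjoint neighborhoods $P_0,P_1$ in $Q$ that
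are columns. An arc in $P_0$ joining its ends runs from the left end
of $Q$ to a point outside $L_0$, so it is not light. The same argument
applies to $P_1$.
\end{proof}

\section{Thin rectangles}\label{sec:thin}

{\em From now on we assume that $G$ acts expansively on $S$, with
constant $\delta<1$.} By compactness, for each $r>0$ there is $N(r)$
such that points at distance $\ge r$ are moved more than $\delta$
apart by some $g$ with $|g|\le N(r)$. Comparing areas gives a constant
$c$ such that at most $cr^{-2}$ disjoint sets can have inradius $\ge
r$.

A rectangle is {\em long} if its ends have diameter $\le\delta/10$ and
are at distance $\ge\delta/2$. A {\em rung} of a rectangle is an arc
that joins the top to the bottom through the interior and misses the
ends.

\begin{lemma}\label{th:spine}
A long rectangle $P$ with $\inr P<r\le\delta/100$ contains a continuum
of diameter $\ge\delta/4$, called a {\em spine}, each point $z$ of
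which is on a rung lying within distance $r$ of $z$.
\end{lemma}

\begin{proof}
The points of $P$ equidistant from the top and the bottom form a
compact set that meets every arc cutting $P$. By (R1) this set crosses
$P$. Hence it contains a continuum on which the distance to the left
end has range $[\delta/8,3\delta/8]$. A point $z$ of this continuum is
at least $\delta/8$ from both ends. The largest open ball in $P$
centered at $z$ has radius $<r$, so it touches the top or the bottom,
and therefore both. Two of its radii form the rung.
\end{proof}

\begin{lemma}\label{th:many}
There is $\eps_0>0$ with the following property. For all $m$ and $r>0$
there is a finite $F\subset G$ such that, whenever $Q$ is long and
$\inr Q<\eps_0$, some $gQ$ with $g\in F$ has $m$ disjoint long columns
of inradius $<r$.
\end{lemma}

\begin{proof}
Put $N=N(\delta/12)$. Choose $\eps\le\delta/100$ so that elements of
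length $\le N$ take sets of diameter $\le2\eps$ to sets of diameter
$\le\delta/10$. Let $P$ be long with $\inr P<\eps$. Its spine has four
points at mutual distances $\ge\delta/12$, and the rungs through them
are disjoint. The two leftmost rungs bound a column, and so do the
other two. Each of these two disjoint columns has a long translate by
an element of length $\le N$.

Given a long $Q$, we use this to build a tree. Its nodes are pairs
$(P,g)$ with $P$ a column of $Q$ and $gP$ long. The root is $(Q,1)$. A
node has two children if $\inr gP<\eps$, and none otherwise. In
generation $t$ the columns are disjoint and $|g|\le Nt$. So for any
$r$, at most
\[
 b_t(r):=cr^{-2}(2Nt+1)^d
\]
nodes of generation $t$ have $\inr gP\ge r$.

Choose $t_0$ with $\sum_{t\ge t_0}2^{-t}b_t(\eps)<1/2$. Choose
$\eps_0$ so that $\inr Q<\eps_0$ implies $\inr gQ<\eps$ for $|g|\le
Nt_0$. For such $Q$ no node before generation $t_0$ is childless, so
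generation $t$ has at least $2^{t-1}$ nodes. For $t$ large in terms of
$m$ and $r$, at least $m$ of those with $\inr gP<r$ have the same $g$.
\end{proof}

We call a long rectangle {\em thin} if its inradius is less than
$\eps_0$.

\begin{lemma}\label{th:capture}
There are a finite $F_0\subset G$ and finitely many rectangles $T^+$,
each with a thin column $T$ missing its ends, such that every
continuum of diameter $\ge\delta/4$ has an $F_0$-translate that
crosses some $T^+$.
\end{lemma}

\begin{proof}
Let $C_n$ be any sequence of continua of diameter $\ge\delta/4$. We
claim that for each $t$, after passing to a subsequence, there are
$2^t$ convergent sequences of continua $K_n\subset C_n$ with disjoint
limits, and for each of them an element $g$ such that
\[
 |g|\le(t+1)N(\delta/4),\qquad \diam gK_n>\delta\ \text{ for all }n.
\]
This is clear for $t=0$. For the inductive step, boundary bumping
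gives two subcontinua of $gK_n$ of diameter $\ge\delta/4$ at distance
$\ge\delta/2$, and we expand each of them.

Fix $m>c\eps_0^{-2}+1$ and a finite $\delta/100$-dense subset of $S$.
If $t$ is large, then $m$ of the sequences have the same $g$, and the
limits of the corresponding $gK_n$ come within $\delta/100$ of the
same two points $x,y$ of that subset, where $\dist(x,y)\ge0.98\delta$.
Remove the open balls of radius $\delta/50$ about $x$ and $y$ to
obtain an annulus. For large $n$, each of these $gK_n$ contains a
continuum in the annulus joining its boundary circles. Along a
subsequence these converge to $m$ disjoint continua.

One of the $m$ disjoint rectangles supplied by (R2) has inradius
$<\eps_0$. Call it $T^+$. It is crossed by $gC_n$ for infinitely many
$n$, and a slightly shorter column $T$ is thin.

By polygonal approximation we can always take $T^+$ from a countable
family fixed in advance. Enumerate the possible pairs $(g,T^+)$. If no
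finite set of them sufficed, we could choose $C_n$ for which the first
$n$ pairs all fail, contradicting what we have just proved.
\end{proof}

Let $\mathcal T$ be the finite set of these thin rectangles $T$.

\begin{lemma}\label{th:force}
There is a finite $F\subset G$ such that for every thin $Q$, some $gQ$
with $g\in F$ has three disjoint columns forcing the same
$T\in\mathcal T$.
\end{lemma}

\begin{proof}
Choose $r\le\delta/100$ so small that no $F_0$-translate of a set of
diameter $\le2r$ meets both a rectangle $T$ and an end of its $T^+$.
Apply Lemma \ref{th:many} with $m$ large, and then apply Lemma
\ref{th:capture} to the spines. By the pigeonhole principle we obtain
$g$ in a fixed finite set, a rectangle $T^+$, and disjoint columns
$P_0,\dots,P_4$ of $gQ$ with these properties. Each $P_l$ contains a
continuum $\Sigma_l\subset T^+$ with points $x_l,y_l$ on the two ends
of $T^+$, and these points lie on rungs $\gamma_l,\gamma_l'$ of $P_l$
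that miss $T$. By (R2) the $\Sigma_l$ have disjoint neighborhoods that
are rows of $T^+$. Number them from bottom to top.

Let $1\le l\le3$, and suppose that an arc $C\subset P_l$ crosses $P_l$
but not $T$. Some arc in $T$ cuts $T$ and misses $C$. It has a subarc
$\sigma$ from a point $u\in\Sigma_{l-1}$ to a point
$v\in\Sigma_{l+1}$. Choose a disc $D$ that misses $u,v$ and has $P_l$
in its interior. Join $x_l$ to $y_l$ by an arc in $D$ lying in the row
around $\Sigma_l$. Its intersection number with $\sigma$ is odd. Close
it up by a path in the connected set $\gamma_l\cup C\cup\gamma_l'$,
which misses $\sigma$. The resulting loop in $D$ has odd intersection
number with $\sigma$. This is impossible, because $u$ and $v$ lie in
the connected set $S\setminus D$. Hence $P_l\to T$.
\end{proof}

\begin{proposition}\label{th:markov}
There are finitely many rectangles $R_i$ and elements $f_i\in G$ such
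that:
\begin{description}
\item[(M1)] $R_i$ has three disjoint columns $P$ with $f_iP\to R_i$.
\item[(M2)] If $gR_i\to R_j$ for some $g\in G$, then $i=j$.
\item[(M3)] For each $r>0$ there is a finite $F\subset G$ such that
every continuum of diameter $\ge r$ has an $F$-translate crossing some
$R_i$.
\item[(M4)] There is a finite $F\subset G$ such that every thin
rectangle has an $F$-translate forcing some $R_i$.
\end{description}
\end{proposition}

\begin{proof}
For $T,T'\in\mathcal T$ write $T\succeq T'$ if a translate of $T$
forces $T'$. This is a preorder on a finite set. Choose one $R_i$ from
each minimal equivalence class. Then (M2) holds, and each $T$
satisfies $T\succeq R_i$ for some $i$. So (M3) and (M4) follow from
Lemmas \ref{th:capture} and \ref{th:force}. Finally apply Lemma
\ref{th:force} to $Q=R_i$. The resulting $T$ satisfies $R_i\succeq T$,
hence $T\succeq R_i$ by minimality. This gives (M1).
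\end{proof}

\section{Leaves}\label{sec:leaves}

A compact set {\em has type $j$} if one of its translates crosses
$R_j$. By (M3) every nondegenerate continuum has at least one type.

We now fix an index $i$ and write $R=R_i$, $f=f_i$. The definitions
below are relative to $i$. A continuum is {\em pure} if it has no type
other than $i$. Subcontinua and translates of pure continua are pure.
By (M1) we have $fR\to R$, and since $G$ is abelian,
\begin{equation}\label{eq:persist}
 X\text{ crosses }gR\ \Longrightarrow\ f^nX\text{ crosses }gR
 \qquad(g\in G,\ n\ge0).
\end{equation}

A column $P$ of $R$ is {\em active} if $f^tP\to R$ for some $t\ge0$. A
row $Q$ of $R$ is {\em active} if $f^tR\to Q$ for some $t\ge0$. In
either case the relation holds for all larger $t$. The rectangle $R$
is active in both senses.

A sequence of arcs $V_n$, indexed by an infinite set of natural
numbers, is {\em contracted} if $\diam f^nV_n\to0$. Translates of
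contracted sequences are contracted.

\begin{lemma}\label{th:active}
\begin{description}
\item[(a)] An active column contains arbitrarily many disjoint active
columns, and an active row contains arbitrarily many disjoint active
rows.
\item[(b)] Every active column contains a contracted sequence of arcs
$V_n$, defined for all large $n$, each of which cuts it.
\item[(c)] Only finitely many terms of a contracted sequence cross a
given translate of $R$, or of an active column.
\end{description}
\end{lemma}

\begin{proof}
(a) Suppose $f^tP\to R$. By (M1), an arc crossing $P$ has three
disjoint subarcs crossing $f^{-t-1}R$. Lemma \ref{th:split} gives two
disjoint active columns in $P$, and we iterate. Suppose next that
$f^tR\to Q$. An arc cutting $Q$ cuts $f^tR$, so by (M1) it has three
disjoint subarcs cutting $f^{t+1}R$. Now use the transpose of Lemma
\ref{th:split}.

(b) Suppose $f^tP\to R$. By (M1) and induction, a fixed arc cutting
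$R$ has $3^{n-t}$ disjoint subarcs cutting $f^{n-t}R$. Each of these
has a subarc that lies in $f^nP$ and cuts it. Let $f^nV_n$ be one of
least diameter.

(c) If $V_n$ crosses $gR$, then by \eqref{eq:persist} the diameter of
$f^nV_n$ is at least the distance between the ends of $gR$. An active
column forces a translate of $R$.
\end{proof}

\begin{definition}
A {\em leaf} is a continuum $H\subset R$ that crosses $R$ and
satisfies:
\begin{description}
\item[(L1)] $H$ is pure.
\item[(L2)] If an open set $U$ meets a translate of $H$, there is
$g\in G$ such that $gC$ meets $U$ for every continuum $C$ crossing
$R$.
\item[(L3)] Every neighborhood of $H$ contains a row of $R$, which in
turn contains two disjoint active rows with $H$ between them.
\end{description}
\end{definition}

\begin{proposition}\label{th:leaves}
Every active row contains a leaf.
\end{proposition}

\begin{proof}
Inside the given row choose active rows $Q_w$, indexed by finite
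binary words, so that $Q_{w0}$ and $Q_{w1}$ are disjoint, lie in
$Q_w$, and $Q_{w0}$ is the lower. For an infinite word $\omega$ put
$H_\omega=\bigcap_nQ_{\omega|n}$. These are uncountably many disjoint
continua crossing $R$. We show that all but countably many are leaves.
Property (L3) holds unless $\omega$ is eventually constant.

Suppose a proper subcontinuum $C$ of $H_\omega$ crosses $R$. From a
countable base of connected open subsets of $R$, choose $W$ meeting
$H_\omega$ and missing $C$. The same $W$ cannot serve for three words:
it would meet the highest and the lowest $H_\omega$, and hence the
continuum $C$ of the middle one. So for all but countably many
$\omega$ there is no such $C$. For these $\omega$:
\begin{equation}\label{eq:conv}
 \text{if continua }C_n\subset Q_{\omega|n}\text{ cross }R,
 \text{ they converge to }H_\omega.
\end{equation}
Thus if an open set $U$ meets $hH_\omega$, there is $n$ such that
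every continuum crossing $Q_{\omega|n}$ meets $h^{-1}U$. Since
$Q_{\omega|n}$ is active, (L2) holds with $g=hf^t$ for large $t$.

For (L1) it suffices to show, given $g$ and $j\ne i$, that at most two
of the $H_\omega$ satisfying \eqref{eq:conv} cross $gR_j$. Suppose
three do. They contain continua $X',X,X''$ that lie in and cross three
disjoint rows of $gR_j$, with $X\subset H_\omega$ in the middle row.
Let $P',P''$ be the $g$-translates of two disjoint active columns of
$R_j$ missing its ends.

For large $n$ the row $Q_{\omega|n}$ misses $X'\cup X''$. By
\eqref{eq:conv}, every continuum $C\subset Q_{\omega|n}$ crossing $R$
then has a point between $X',X''$ and between $P',P''$, and also a
point very near an end of $gR_j$. By Lemma \ref{th:trap}, $C$ crosses
$P'$ or $P''$. Hence $f_j^sQ_{\omega|n}\to gR_j$ for large $s$. As
$Q_{\omega|n}$ is active, this contradicts (M2).
\end{proof}

The next lemma is where we need to separate pairs of points, and not
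merely to expand continua.

\begin{lemma}\label{th:bigon}
There is $\eps_1>0$ with the following property. Let $E$ be a pure
continuum. Let $D_n$ be discs, each bounded by two arcs
$\alpha_n,\beta_n$ with common endpoints $x_n,y_n$. Assume that
$(\alpha_n)$ is contracted, that every neighborhood of $E$ contains
$\beta_n$ for large $n$, and that $x_n,y_n$ converge to distinct
points $x,y$. Then there is $k\in G$ such that $kE$ crosses $R$ and
$\inr kD_n\ge\eps_1$ for large $n$.
\end{lemma}

\begin{proof}
Choose $g$ with $\dist(gx,gy)>\delta$. For large $n$ the disc $gD_n$
is a long rectangle, whose ends are small boundary arcs around $gx_n$
and $gy_n$. Both $g\alpha_n$ and $g\beta_n$ cross it. If it were thin
for infinitely many $n$, then by (M4) some fixed $hR_j$ would be
crossed by both $\alpha_n$ and $\beta_n$ for infinitely many $n$. But
$j=i$ contradicts Lemma \ref{th:active}(c), and $j\ne i$ contradicts
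the purity of $E$, by (R1). So $\inr gD_n\ge\eps_0$ for large $n$.

Since $\diam gE>\delta$, (M3) gives $h$ in a fixed finite set such
that $hgE$ crosses $R$. Take $k=hg$.
\end{proof}

\section{Grids and markers}\label{sec:markers}

A {\em grid} in $R$ consists of three disjoint active columns
$P^-,P^0,P^+$, listed from left to right, and disjoint active rows
$Q_0,\dots,Q_{2m}$, listed from bottom to top. For $1\le a\le m$, the
{\em cell} $Z_a$ is the set of points that are between $P^-$ and $P^+$
and between $Q_{2a-2}$ and $Q_{2a}$. It is open in $S$, possibly
disconnected, and contains the compact set
\[
 K_a:=P^0\cap Q_{2a-1}.
\]

\begin{lemma}\label{th:cells}
Suppose a continuum $C$ crosses every row of a grid. A continuum that
misses $C$, and crosses neither $P^-$ nor $P^+$, meets at most one
cell.
\end{lemma}

\begin{proof}
If it meets a cell, it lies in $R$ by Lemma \ref{th:trap}. If it met
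two cells it would then cut a row of the grid, and so meet $C$.
\end{proof}

In each rectangle $R=R_i$ we fix, once and for all:
\begin{itemize}
\item a grid with five cells;
\item disjoint active columns $P',P''\subset P^0$;
\item for each $a$, disjoint active rows $Q_a^1,Q_a^2,Q_a^3\subset
Q_{2a-1}$, listed from bottom to top;
\item for each $a$, an arc $\sigma_a\subset K_a$ that cuts $Q_{2a-1}$
and lies between $P'$ and $P''$;
\item an integer $t=t_i\ge0$ such that $f^tP'$ and $f^tP''$ force
every $Q_a^l$.
\end{itemize}

\begin{definition}
Let $\Theta_a$ be the component of $K_a\cup f^tK_a$ containing
$\sigma_a$. The finitely many continua obtained in this way from all
the rectangles $R_i$ are the {\em markers}.
\end{definition}

\begin{lemma}\label{th:fat}
For each $r>0$ there is $r'>0$ with the following property. If two
pure continua $X,X'$ miss an open ball $U$ of radius $r$, then some
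translate of a marker meets $U$ and is at distance $\ge r'$ from
$X\cup X'$.
\end{lemma}

\begin{proof}
Every ball of radius $r$ contains one of finitely many balls of radius
$r/2$. So we may fix $U$ and let $r'$ depend on it.

We first find a continuum $C\subset U$ having a type $j\ne i$. Some
translate of $U$ contains two points more than $\delta$ apart, and
hence a thin rectangle around an arc joining them. By (M4), some
translate of $U$ contains a rectangle $Q$ forcing some $R_j$. If $j\ne
i$, use an arc in $Q$ crossing it. If $j=i$, take a contracted
sequence of arcs cutting $R$. They cut $Q$, so they have subarcs in
$Q$ with diameters bounded below. By (M3) and Lemma
\ref{th:active}(c), these subarcs eventually have a type other than
$i$.

Now work with the grid fixed in $R_j$, and put $h=f_j^{t_j}$. Choose
$g$ so that both $gC$ and $h^{-1}gC$ cross all its rows. No translate
of $X$ or $X'$ crosses an active column of $R_j$. By Lemma
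\ref{th:cells}, each of $gX,gX'$ meets at most one $Z_a$ and at most
one $hZ_a$. As there are five cells, for some $a$ both miss the open
neighborhood $Z_a\cup hZ_a$ of $\Theta_a$. This bounds the distance
from $g^{-1}\Theta_a$ to $X\cup X'$ from below, independently of $X$
and $X'$. Finally $gC$ meets $\sigma_a$, so $g^{-1}\Theta_a$ meets
$U$.
\end{proof}

\subsection*{Good points}

A point $q$ of a leaf $H$ is {\em good} if $q\in\Int R$ and $fq\ne q$.
We then also call $gq$ a good point of $gH$.

Every nondegenerate subcontinuum of $H\cap\Int R$ contains a good
point. Otherwise one of its translates would cross $R$ and be fixed
pointwise by $f$. That is impossible, since by (M1) the translate has
a subcontinuum in a proper column whose image under $f$ crosses $R$.

\begin{definition}
A sequence $k_n\in G$ is {\em magnifying} if there are continua $E_n$
in a fixed translate of a leaf, converging to a single good point of
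it, such that each $k_nE_n$ crosses $R$.
\end{definition}

\begin{lemma}\label{th:squeeze}
Let $(k_n)$ be magnifying, and let $X_n,Y_n$ be continua crossing a
fixed translate of $R$. Then $\dist(k_nX_n,k_nY_n)\to0$.
\end{lemma}

\begin{proof}
Suppose not, and pass to a subsequence on which the distances are
bounded below. Because $G$ is abelian, they remain bounded below if we
multiply all the $k_n$ by a fixed element, or translate all the
$X_n,Y_n$ by a fixed element. So we may assume that the $E_n$ lie in a
leaf $H$ and converge to a good point $q\in H$. Choose a closed ball
$J\subset\Int R$ centered at $q$, of radius $2\rho$, with
\[
 fJ\cap J=\varnothing.
\]

By (M3), (L1) and (R1), there are a finite $F\subset G$ and a
neighborhood of $H$ in which every continuum of diameter $\ge\rho$
crosses some $hR$ with $h\in F$. In that neighborhood take a row $Q$
and active rows $Q',Q''\subset Q$ as in (L3). After a fixed
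translation, $X_n$ and $Y_n$ both cross $Q'$ and $Q''$. For each $h\in
F$ choose an active column $P_h$ with $q\notin hP_h$. For large $n$,
$E_n$ misses every $hP_h$.

Take a grid with $|F|+1$ cells. After multiplying the $k_n$ by a fixed
power of $f$, the continua $k_nE_n$ cross all its rows. For each $n$
and each $h\in F$, Lemma \ref{th:active}(b),(c) gives an arc
$V_{h,n}\subset hP_h$ cutting $hP_h$ such that $k_nV_{h,n}$ crosses
neither $P^-$ nor $P^+$. By Lemma \ref{th:cells}, some cell $Z_a$
misses $k_nV_{h,n}$ for all $h\in F$. Pass to a subsequence on which
$a$ is constant and points $y_n\in k_nE_n\cap K_a$ converge. Let
$U\subset Z_a$ be an open ball about their limit, too small to meet
both $k_nX_n$ and $k_nY_n$ for any $n$.

We claim that $k_n^{-1}U\subset J$ for large $n$. This connected open
set meets $E_n$. If it is not in $J$, it contains an arc in $J$ of
diameter $\ge\rho$ starting on $E_n$. If the arc lies in $Q$, it
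crosses some $hR$ and so meets $V_{h,n}$. If it leaves $Q$, it cuts
$Q'$ or $Q''$ and so meets both $X_n$ and $Y_n$. The choice of $U$
excludes both possibilities.

For large $n$ the ball $U$ contains $y_n$, so it meets a translate of
$H$. Let $g$ be given by (L2). Both $k_nE_n$ and $fk_nE_n$ cross $R$,
so $gk_nE_n$ and $gfk_nE_n$ meet $U$. By commutativity, $gE_n$ and
$fgE_n$ meet $k_n^{-1}U\subset J$. In the limit both $gq$ and $fgq$
lie in $J$, a contradiction.
\end{proof}

\begin{proposition}\label{th:key}
Let $g\in G$, let $(k_n)$ be magnifying, and let $D_n$ be discs with
$\inr k_nD_n$ bounded away from $0$. Let $X_n,X_n'$ be pure continua
missing $\Int D_n$, with $X_n$ crossing $gR$. Then for large $n$ some
translate of a marker meets $\Int D_n$, misses $X_n\cup X_n'$, and
does not cross $gR$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{th:fat} to a ball in $k_nD_n$. We obtain translates
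$Y_n$ of markers that meet $\Int D_n$, with
$\dist(k_nY_n,k_n(X_n\cup X_n'))$ bounded away from $0$. By Lemma
\ref{th:squeeze}, only finitely many $Y_n$ cross $gR$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Call a disc {\em occupied} if its interior contains a translate of a
marker. The theorem will follow quickly from the next statement.

\begin{proposition}\label{th:three}
Every marker contains the boundaries of three occupied discs with
disjoint interiors.
\end{proposition}

Fix a marker $\Theta=\Theta_a$ belonging to $R=R_i$, with the data
chosen in Section \ref{sec:markers}. There are two cases.

\subsection*{Case 1: no leaf of $R$ contains an arc in $\Int R$}

\begin{lemma}\label{th:tiny}
For every good point $q$ of a leaf $H$ there are discs $D_m$
converging to $\{q\}$, and a magnifying sequence $(k_m)$, with $\inr
k_mD_m\ge\eps_1$.
\end{lemma}

\begin{proof}
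Let $E\subset H\cap\Int R$ be a small nondegenerate continuum
containing $q$. It contains no arc, so it is not locally connected.
Hence there is a closed ball $J$, centered at a point $x\in E$ and of
radius $2\rho\le\diam E$, such that points from infinitely many
different components of $E\cap J$ converge to $x$. By boundary
bumping, infinitely many of these components contain a continuum of
diameter $\ge\rho/2$ within distance $\rho$ of $x$. By (M3) and
purity, infinitely many of these continua cross the same $gR$. Shrink
them so that they lie in $gR$ and still cross it.

Let $P$ be the $g$-translate of an active column missing the ends of
$R$. Choose $\eta<\rho/2$ smaller than the distance from $P$ to the
ends of $gR$. By (R2) there are arbitrarily many disjoint rows of
$gR$, each containing two of our continua. Choose such a pair $C,C'$
in a row of inradius $<\eta$. The set of points between $C$ and $C'$
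lies in that row, and its frontier lies in $C\cup C'$ and the ends of
$gR$. So every point of $P$ between $C$ and $C'$ is within $\eta$ of
$C\cup C'$.

Take a contracted sequence of arcs in $P$ cutting $P$. The $n$th arc
has a subarc $\alpha_n$ from $C$ to $C'$ whose other points are
between $C$ and $C'$. Thus $\alpha_n$ lies within $3\rho/2$ of $x$.
Join its endpoints by an arc $\beta_n$ in the $1/n$-neighborhood of
$E$.

Since $C,C'$ lie in different components of $E\cap J$, this set is a
union of disjoint compact sets $A\supset C$ and $A'\supset C'$. For
large $n$, each point of $\alpha_n\cap\beta_n$ is within $1/n$ of
exactly one of $A,A'$, and both occur. So some subarc of $\alpha_n$
meets $\beta_n$ only in its endpoints, one near $A$ and one near $A'$.
Together with a subarc of $\beta_n$ it bounds a disc within $2\diam E$
of $q$. Along a subsequence the endpoints converge to distinct points.

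By Lemma \ref{th:bigon} there are $k\in G$ and one of these discs,
$D$, such that $kE$ crosses $R$ and $\inr kD\ge\eps_1$. Now let $E$
shrink to $q$.
\end{proof}

Fix $l\in\{1,2,3\}$. In $Q_a^l$ choose three disjoint active rows
missing its top and bottom, and in them leaves $H',H,H''$, with $H$ in
the middle. Let $O$ be the component of $\Int Q_a^l\cap\Int P^0$
containing a point of $H\cap\sigma_a$. By a theorem of
Ker\'ekj\'art\'o \cite{Ker}, each component of the intersection of two
plane Jordan domains is a Jordan domain. So $\overline O$ is a disc.
It lies in $K_a$ and meets $\sigma_a$, hence it lies in $\Theta$.

Choose a good point $q\in H\cap O$ between $P'$ and $P''$, and take
$D_m,k_m$ from Lemma \ref{th:tiny}. Choose $s\ge0$ such that $P'$ and
$P''$ force $f^{-s}R$. The leaf $H'$ crosses $f^{-s}R$ by
\eqref{eq:persist}. For large $m$ the disc $D_m$ lies in $O$, between
$H'$ and $H''$, and between $P'$ and $P''$. By Proposition
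\ref{th:key}, for large $m$ some translate $Y$ of a marker meets
$D_m$, misses $H'\cup H''$, and crosses neither $P'$ nor $P''$. By
Lemma \ref{th:trap}, $Y\subset\Int Q_a^l\cap\Int P^0$, and therefore
$Y\subset O$.

Thus $\overline O$ is occupied. The three values of $l$ give disjoint
discs, which proves Proposition \ref{th:three} in Case 1.

\subsection*{Case 2: some leaf of $R$ contains an arc in $\Int R$}

Shrink the arc so that all its points are good. One of its translates
crosses $Q_{2a-1}$, and so has a subarc $B_0\subset K_a$ crossing
$P^0$. Then $B_0$ has disjoint subarcs crossing $P'$ and $P''$. Apply
$f^t$. The image of the first contains arcs $b_1\subset Q_a^1$ and
$b_3\subset Q_a^3$ crossing these rows. The image of the second
contains an arc $b_2\subset Q_a^2$ crossing that row. The arc $f^tB_0$
meets $\sigma_a$, so it lies in $\Theta$.

\begin{lemma}\label{th:straight}
There are disjoint active columns $L^-,L^+\subset P^0$, spanning a
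column $C$, and a subarc $b$ of $b_2$ joining the ends of $C$ through
$\Int C$, along which all points of $L^-$ precede all points of $L^+$.
\end{lemma}

\begin{proof}
Take three disjoint active columns in $P^0$. Choose $N$ so that $b_2$
does not have $3^N$ disjoint subarcs crossing the middle one, which we
call $C_{N+1}$. In the other two choose disjoint active columns
$L_1^\pm,\dots,L_N^\pm$, numbered from the outside inward. Let $C_l$
be the column spanned by $L_l^-$ and $L_l^+$. If the lemma fails,
every subarc of $b_2$ crossing $C_l$ travels between $L_l^-$ and
$L_l^+$ at least three times, and so has three disjoint subarcs
crossing $C_{l+1}$. This contradicts the choice of $N$.
\end{proof}

Choose $p\in b\setminus(L^-\cup L^+)$ dividing $b$ into an arc $b^-$
missing $L^+$ and an arc $b^+$ missing $L^-$. Let $B$ be the smallest
subarc of $f^tB_0$ containing $b_1$, $b_3$ and $p$. It is pure, and
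$p$ is one of its endpoints. Exchanging left and right if necessary,
we may assume $B\cap b=b^-$.

\paragraph{Three pairs of discs.}
In each of $L^-,L^+$ choose three disjoint active columns missing the
ends of $C$. In each of the outer two choose a contracted sequence as
in Lemma \ref{th:active}(b). For each large $n$ this gives two arcs in
$L^-$ and two in $L^+$, which we take to run from the bottom of $R$ to
the top. Each meets $b_1$ before it first meets $b$, and meets $b_3$
after it last meets $b$. From these arcs $V$ we extract subarcs of
three kinds, called {\em gates}.
\begin{enumerate}
\item For $V\subset L^-$: the subarc from the last point of $V\cap b$
to the next point of $B$.
\item For $V\subset L^-$: the subarc from the first point of $V\cap b$
back to the preceding point of $B$.
\item For $V\subset L^+$: a subarc that meets $B$ only in its
endpoints, these being in different components of $C\setminus b$. It
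exists because $V\cap B$ misses $b$ and meets both components.
\end{enumerate}
For each $n$ there are two gates of each kind. A gate meets $B$ only
in its endpoints. It meets $b$, so its other points are between $b_1$
and $b_3$. Hence it lies in $K_a$, and therefore in $\Theta$.

The distance between the endpoints of a gate is bounded below
independently of $n$. For the first two kinds, one endpoint is in the
closure of $B\setminus b$, and the other is in a fixed compact subset
of $b$ missing the ends of $C$. For the third kind, the endpoints lie
in the two disjoint compact sets into which $b$ divides $B\cap L^+$.

Cut $S$ open along $B$ to obtain a disc $\hat S$, in which the six
gates become disjoint chords. The upper side $I_1$ of $b^-$, its lower
side $I_2$, and $I_3=b^+$ are three arcs in $\hat S$ starting at $p$.
We claim:
\begin{quote}
A gate of kind $l$ separates the endpoints of $I_l$ in $\hat S$, and
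misses the other two arcs.
\end{quote}
For $l=1,2$, the gate misses $b^+$, has one endpoint in the interior
of the boundary arc $I_l$, and has the other outside $I_1\cup I_2$.
For $l=3$, the gate misses $b^-$, and the subarc of $B$ between its
endpoints misses $b$. Together they form a Jordan curve whose
intersection number with $b$ is odd. This curve therefore separates
the endpoints of $b^+$, and the claim follows.

A gate and the subarc of $B$ between its endpoints bound two discs in
$S$, which correspond to the two sides of the chord in $\hat S$. To
each gate assign the disc corresponding to the side away from $p$. By
the claim, discs of the same kind are nested, and discs of different
kinds have disjoint interiors. All their boundaries lie in $\Theta$.

Fix a kind, and let $D_n'\subset D_n$ be its two discs. It remains to
prove:
\begin{equation}\label{eq:goal}
 D_n\text{ is occupied for all large }n.
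\end{equation}

\paragraph{Leaving $D_n$ requires a crossing.}
Put $X_n=B\setminus\Int D_n'$. Each component of
$B\setminus\partial D_n'$ contains an endpoint of $B$, and lies
entirely inside or entirely outside $D_n'$. So $X_n$ is a subarc of
$B$, and it contains $B\cap\partial D_n'$ and $B\cap\partial D_n$.
Choose $s$ such that $f^{-s}R$ is forced by $P^-$, by $P^+$, and by
the middle columns chosen in $L^-$ and $L^+$.

\begin{lemma}\label{th:exit}
A continuum $Y$ that misses $X_n$, meets $\Int D_n'$, and is not
contained in $\Int D_n$, crosses $f^{-s}R$. The arc $X_n$ also crosses
$f^{-s}R$.
\end{lemma}

\begin{proof}
$Y$ meets $\partial D_n$, so it contains a point $y$ of the gate of
$D_n$ other than its endpoints. Let $Y_0$ be the component of
$Y\setminus\Int D_n'$ containing $y$. It misses all of $B$, and by
boundary bumping it meets the gate of $D_n'$. Apply Lemma
\ref{th:trap} with $b_1,b_3$ and $P^-,P^+$. Either $Y_0$ crosses one
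of $P^\pm$, or it lies in $R$ and so crosses the middle column between
the two gates. This proves the first statement.

The boundaries of small disc neighborhoods of $X_n$ satisfy the
hypotheses on $Y$. So the second statement follows from (R1).
\end{proof}

\begin{lemma}\label{th:open}
Every infinite set of indices contains a sequence $n_m$ for which
there is a magnifying sequence $(k_m)$ with $\inr k_mD'_{n_m}$ bounded
away from $0$.
\end{lemma}

\begin{proof}
Let $n$ range over the given set. Recall that $B$ lies in a translate
of a leaf and consists of good points.

Suppose first that $\inr f^nD_n'$ is bounded away from $0$ along a
subsequence. Since $B$ crosses $R$, by (M1) it has $3^n$ disjoint
subarcs whose images under $f^n$ cross $R$. The smallest of them
converge to a point along a further subsequence. There the elements
$f^n$ are magnifying.

Suppose now that $\inr f^nD_n'\to0$. Measure the lengths of subarcs of
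$B$ in a fixed parametrization by $[0,1]$. Call a sequence of discs
$\Delta_n\subset D_n'$ {\em admissible} if $\Delta_n$ is bounded by a
subarc $\beta_n$ of $B$ and an arc $\alpha_n$, where $(\alpha_n)$ is
contracted. The sequence $D_n'$ is admissible, with the lengths of the
$\beta_n$ bounded below. We claim that an admissible sequence can be
replaced by another in which each length is multiplied by a factor in
$[1/6,2/3]$.

Divide $\beta_n$ into thirds. Let $J_1,J_2$ be the images under $f^n$
of the first two, and let $J_3$ be the image of the last third
together with $\alpha_n$. The three closed sets
\[
 \{z\in f^n\Delta_n:\ \dist(z,J_l)=\dist(z,\partial f^n\Delta_n)\},
 \qquad l=1,2,3,
\]
cover the disc and contain the respective $J_l$. By Sperner's lemma
they have a common point. So an open ball in $f^n\Delta_n$ touches
$J_1,J_2,J_3$ at points $u,v,w$. Put $w'=w$ if $w\notin f^n\alpha_n$,
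and otherwise let $w'$ be the final endpoint of $f^n\beta_n$.

The subarcs of $f^n\beta_n$ from $u$ to $v$ and from $v$ to $w'$ each
account for at most $2/3$ of the length of $\beta_n$, and one of them
for at least $1/6$. Close that one up by two radii of the ball,
followed if necessary by the part of $f^n\alpha_n$ from $w$ to $w'$.
The closing arc has diameter at most $2\inr f^nD_n'+\diam
f^n\alpha_n$, which tends to $0$. Applying $f^{-n}$ to the enclosed
disc proves the claim.

Use the claim $m$ times. Along a subsequence, the resulting arcs
$\beta_n$ converge to a nondegenerate subarc $E_m\subset B$ of length
$\le(2/3)^m$. Lemma \ref{th:bigon} gives $k_m$ and $n_m$ such that
$k_mE_m$ crosses $R$ and $\inr k_mD'_{n_m}\ge\eps_1$. A subsequence of
the $E_m$ converges to a point of $B$, and along it $(k_m)$ is
magnifying.
\end{proof}

Suppose \eqref{eq:goal} fails, and apply Lemma \ref{th:open} to the
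set of $n$ for which $D_n$ is not occupied. By Lemma \ref{th:exit} the
pure arcs $X_{n_m}$ cross $f^{-s}R$, so Proposition \ref{th:key}
applies. For large $m$, some translate of a marker meets $\Int
D'_{n_m}$, misses $X_{n_m}$, and does not cross $f^{-s}R$. By Lemma
\ref{th:exit} it lies in $\Int D_{n_m}$, a contradiction. This proves
\eqref{eq:goal}, and with it Proposition \ref{th:three}. \qed

\subsection*{Exponential growth}

For each marker choose three discs as in Proposition \ref{th:three},
and let $\mathcal D$ be the finite set of all of them. For each
$D\in\mathcal D$ choose a marker $\Theta$ and $g\in G$ with
$g\Theta\subset\Int D$. Let $L$ bound the lengths of these elements.

Let $D_1,D_2,D_3$ be the discs chosen for $\Theta$. The connected set
$S\setminus\Int D$ misses each $\partial(gD_l)$, so it either misses
$gD_l$ or lies in its interior. The second possibility occurs for at
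most one $l$. Hence two of the discs $gD_l$ lie in $D$.

By induction, each $D\in\mathcal D$ contains $2^n$ discs with disjoint
interiors, all of the form $gD'$ with $D'\in\mathcal D$ and $|g|\le
Ln$. Therefore
\[
 2^n\le|\mathcal D|\,(2Ln+1)^d\qquad\text{for all }n,
\]
which is false. So the action of $G$ is not expansive, and Theorem
\ref{th:main} is proved. \qed

\end{document}
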